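# Efficient estimation of the Blumenthal–Getoor indices of an Itô semimartingale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the successive Blumenthal–Getoor indices $\alpha_1>\dots>\alpha_M>\alpha_1/2$ of a discretely observed Itô semimartingale with a Brownian part. The volatility and the possibly asymmetric jump intensities are unknown stochastic processes. Our estimator satisfies a stable central limit theorem at the rates $(n/\log n)^{\alpha_m/2-\alpha_1/4}$, previously attained only for Lévy processes and, for $M=1$, in parametric models. We also prove local asymptotic normality for every $M$. It shows that both the rates and the asymptotic covariance of the estimator are optimal.

## 1. Model and results

Let $X$ be an Itô semimartingale on $[0,1]$ with differential characteristics $(b_t,c_t,\nu_t)$ for the truncation $x1_{|x|\le1}$. Let $\tilde\mu$ be its compensated jump measure. We observe $\Delta_iX=X_{t_i}-X_{t_{i-1}}$ for $1\le i\le n$, where $t_i=ih$ and $h=1/n$.

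**Assumption A.** The integer $M$ is known. There are constants $2>\alpha=\alpha_1>\dots>\alpha_M>\alpha/2>\rho\ge0$, $H\in(\alpha/4,1/2]$ and $K$ such that the following holds, with $c$ and $r_m^\pm$ càdlàg and adapted.

* **(A1)** $|b_t|\le K$, $\;1/K\le c_t\le K$, $\;0\le r^\pm_{m,t}\le K$, and
$$\Big|\nu_t(\{y:\pm y>x\})-\sum_{m=1}^M r^\pm_{m,t}\,x^{-\alpha_m}\Big|\le Kx^{-\rho},\qquad 0<x\le1 .$$
* **(A2)** Each of $c$ and $r_m^\pm$ is a sum $V'+V''$ of adapted processes with $|V'_t-V'_s|\le K(t-s)^H$ and $E[(V''_t-V''_s)^2\mid\mathcal F_s]\le K(t-s)$ for $s<t$.
* **(A3)** $r^+_{m,0}+r^-_{m,0}>0$ almost surely, for every $m$.

With constant characteristics this is the model of Mies [8]. Condition (A2) allows semimartingale and rough coefficients, leverage, and common jumps of $X$ and $c$.

### 1.1 Best previous results

Put $\gamma_m=\alpha_m-\alpha/2$.

*Lévy processes.* Reiß [9] obtained the rate $n^{\alpha/4-\epsilon}$ for $\alpha$. Mies [8] showed that a system of moment equations has a root which estimates $\alpha_m$ at the rate $(n/\log n)^{\gamma_m/2}$. Its variance depends on the chosen moment functions. He conjectured that these rates are optimal.

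*Parametric models with one symmetric component.* Bayraktar and Clément [3] proved local asymptotic normality (LAN) and efficiency of the maximum likelihood estimator for Brownian motion plus one symmetric stable process. This confirms the conjecture in that case. They also attained the optimal rate for parametric stochastic differential equations with one symmetric locally stable driver.

*Nonparametric semimartingales.* The rate for $\alpha$ was improved from $n^{\alpha/10}$ (Aït-Sahalia and Jacod [1]) to $n^{\alpha/8}$ (Jing et al. [7]) and then to $n^{\alpha/4-\epsilon}$ (Bull [4]). To my knowledge, Bull's rate is the best available. For $M\ge2$, Aït-Sahalia and Jacod [2] gave estimators with slower rates and no central limit theorem. They also showed that indices below $\alpha/2$ are in general not identifiable.

### 1.2 New results

Write $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_M)^\top$ and
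$$\tau=\sqrt{(2-\alpha)h\log n},\qquad D_n=\operatorname{diag}(\tau^{-\gamma_m}),\qquad w^\pm_m(t)=r^\pm_{m,t-}\,c_{t-}^{-\alpha_m/2}.$$
Let $k_a(z)=az^{-1-a}$ and $\dot k_a=\partial_ak_a$. Define
$$k=(k_{\alpha_1},\dots,k_{\alpha_M},\dot k_{\alpha_1},\dots,\dot k_{\alpha_M})^\top,\qquad \psi=\frac{k}{k_\alpha}1_{(1,\infty)},\qquad \Gamma=\int_1^\infty\psi\psi^\top k_\alpha\,dz .$$
The matrix $\Gamma$ is positive definite. In terms of its $M\times M$ blocks, let $S=\Gamma_{22}-\Gamma_{21}\Gamma_{11}^{-1}\Gamma_{12}$. Explicitly,
$$S_{ml}=\frac{s_ms_l}{\alpha(\gamma_m+\gamma_l)},\qquad s_m=\frac{\alpha_m}{2\gamma_m}\prod_{j\ne m}\frac{\gamma_m-\gamma_j}{\gamma_m+\gamma_j}.$$
To see this, note that $\int_1^\infty k_ak_{a'}/k_\alpha=aa'/(\alpha(x+y))$, where $x=a-\alpha/2$ and $y=a'-\alpha/2$. By Cauchy's determinant, projecting out the $k_{\alpha_j}$ multiplies this kernel by $\prod_j\frac{(x-\gamma_j)(y-\gamma_j)}{(x+\gamma_j)(y+\gamma_j)}$. Now differentiate in $a$ and $a'$.

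When $r_1^\pm\ge1/K$, define
$$\mathcal I=\sum_\pm\int_0^1\frac{\operatorname{diag}(w^\pm)\,S\operatorname{diag}(w^\pm)}{w_1^\pm}\,dt .$$
This matrix is positive definite by (A3). Below, $MN$ denotes a mixed normal law.

**Theorem 1.** Under Assumption A, the estimators of Section 2 satisfy the following.

**(a)** With $\bar w_m=\int_0^1(w_m^++w_m^-)\,dt$, stably in law,
$$D_n(\hat{\boldsymbol\alpha}^{0}-\boldsymbol\alpha)\to MN\big(0,\ \bar w_1\operatorname{diag}(\bar w)^{-1}S^{-1}\operatorname{diag}(\bar w)^{-1}\big).$$

**(b)** If $r_1^\pm\ge1/K$, then $D_n(\hat{\boldsymbol\alpha}-\boldsymbol\alpha)\to MN(0,\mathcal I^{-1})$ stably in law.

**(c)** Fix $s\in(0,1)$ and let $R_m^\pm=\int_s^1r^\pm_{m,t}\,dt$. With $\hat\alpha_m$ taken from either (a) or (b),
$$\hat R^\pm_m-R^\pm_m=R^\pm_m\,(\hat\alpha_m-\alpha_m)\log\tau+O_P(\tau^{\gamma_m}).$$

For $M=1$ the two estimators coincide, and
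$$\Big(\frac n{\log n}\Big)^{\alpha/4}(\hat\alpha-\alpha)\to MN\bigg(0,\ \frac{\alpha^2(2-\alpha)^{\alpha/2}}{\int_0^1(r^+_t+r^-_t)\,c_t^{-\alpha/2}\,dt}\bigg).$$
For a symmetric Lévy process this is the parametric bound of [3].

To state the lower bound, define for a bounded predictable matrix process $W$ with $2M$ columns
$$\mathcal Z_n^\pm(W)=\tau^{\alpha/2}\int_0^1\!\!\int_{|x|\le1}W(t)\,\psi\Big(\frac{\pm x}{\tau\sqrt{c_{t-}}}\Big)\,\tilde\mu(dt,dx).$$

**Theorem 2.** Suppose that Assumption A holds with deterministic characteristics, that all $r_m^\pm\ge1/K$, and that $\nu_t(dx)=\sum_mr^\pm_{m,t}k_{\alpha_m}(|x|)\,dx$ on $\pm x>0$. Let $a\in\mathbb R^M$ and let $e^\pm:[0,1]\to\mathbb R^M$ be $H$-Hölder. Let $P^n_{a,e}$ be the law of the observations when the indices and intensities are replaced by
$$\alpha^n_m=\alpha_m+\tau^{\gamma_m}a_m,\qquad r^{n,\pm}_m=(w_m^\pm+\tau^{\gamma_m}e_m^\pm)\,\tau^{-\alpha_m}(\tau\sqrt c)^{\alpha_m^n}.$$

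**(a)** With $g^\pm=(e^\pm,\operatorname{diag}(w^\pm)a)\in\mathbb R^{2M}$ and $V=\sum_\pm\int_0^1 g^{\pm\top}\Gamma g^\pm/w_1^\pm\,dt$,
$$\log\frac{dP^n_{a,e}}{dP^n_{0,0}}=\sum_\pm\mathcal Z_n^\pm(g^{\pm\top}/w_1^\pm)-\frac V2+o_P(1),$$
and the sum converges in law to $N(0,V)$.

**(b)** For every sequence of estimators $\check{\boldsymbol\alpha}$ and every subconvex loss $\ell$,
$$\sup_{F\text{ finite}}\ \liminf_{n}\ \max_{(a,e)\in F}E^n_{a,e}\,\ell\big(D_n(\check{\boldsymbol\alpha}-\boldsymbol\alpha^n)\big)\ \ge\ E\,\ell\big(N(0,\mathcal I^{-1})\big).$$
If $X$ is a Lévy process, constant $e^\pm$ suffice.

**(c)** Under every $P^n_{a,e}$, we have $D_n(\hat{\boldsymbol\alpha}-\boldsymbol\alpha^n)\to N(0,\mathcal I^{-1})$. Hence $\hat{\boldsymbol\alpha}$ attains the bound for bounded continuous $\ell$.

These theorems improve on the literature in three ways.

1. For semimartingales, they remove the loss $n^\epsilon$ in [4] and give the optimal constant.
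2. For $M\ge2$, they give a central limit theorem for semimartingales, at the optimal rates.
3. For Lévy processes, they prove Mies's conjecture for every $M$ and all positive, possibly asymmetric, intensities, and they attain the optimal variance. An unknown volatility, an unknown remainder in (A1), and not knowing that the characteristics are constant all cost nothing asymptotically.

The scope has limits. Bull [4] allows the volatility and the initial intensities to vanish, so his assumptions and ours are not nested. The lower bound is proved in the submodel with deterministic characteristics. We do not revisit volatility estimation, where efficient estimators are known [6, 8]. The construction is asymptotic and has not been tuned for practical use.

## 2. The estimator

We use smooth thresholds, as in [7], and match moments of an approximating Lévy process, as in [8]. The idea of cancelling higher-order bias with neighbouring increments comes from [4]. The new step is to expand the local moment map around a Gaussian law with estimated variance, invert the expansion as a power series, and estimate each monomial by a product over consecutive increments. For $M=1$, the result behaves like Hill's estimator [5] applied to the unobserved jumps larger than $\tau\sqrt{c_t}$.

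Any quantity that is undefined below is set to $0$.

**Step 1: pilot.** Let $n_0=\lfloor n/\log n\rfloor$. Fix an even, nonnegative, nonzero $F\in C_c^\infty$ that vanishes on $[-1,1]$. Put
$$N_j=\sum_{i\le n_0}F(2^jn^{1/3}\Delta_iX),\qquad 0\le j<2M.$$
Choose measurably $2\ge\tilde\alpha_1\ge\dots\ge\tilde\alpha_M\ge0$ and $\tilde a\in\mathbb R^M$ so that $\max_j|N_j-\sum_m\tilde a_m2^{j\tilde\alpha_m}|$ is within $1$ of its infimum. Write $\tilde k,\tilde\psi,\tilde S$ for $k,\psi,S$ evaluated at $\tilde{\boldsymbol\alpha}$.

**Step 2: thresholds.** Let $p$ be an integer with
$$p>20/\min(\alpha,2-\alpha),\tag{1}$$
or use the data-driven value $\hat p=\lceil21/\min(\tilde\alpha_1,2-\tilde\alpha_1)\rceil$. Put $\eta=1/\log\log n$, $\;\ell_n=\lceil n^{3/p}\rceil$, $\;T^2=(1+5\eta)(2-\tilde\alpha_1)\log n$, and
$$\hat c_i=\frac1{\log n}\vee\frac1{\ell_n}\sum_{j=i-\ell_n+1}^i\big(n(\Delta_jX)^2\wedge\log^2n\big),\qquad\tau_i=T\sqrt{h\hat c_i}.$$

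**Step 3: local statistics.** For a difference $\pi$ of two Lévy measures, write
$$L_\pi f(y)=\int\big(f(y+z)-f(y)-z1_{|z|\le1}f'(y)\big)\,\pi(dz).$$
Let $G_sf(y)=Ef(y+\sqrt s\,Z/T)$, where the expectation is over a standard normal $Z$ independent of everything else.

Fix $\chi\in C_c^\infty$ equal to $1$ on $[-1,1]$. Fix smooth $\chi_n$ with $1_{[1+\eta,1/\eta]}\le\chi_n\le1_{[1,2/\eta]}$ and $\|\chi_n^{(j)}\|_\infty\le C_j\eta^{-j}$. Define operators and test functions indexed by $\mathcal C\cup\mathcal J$, where $\mathcal C=\{1,2\}$ and $\mathcal J=\{\pm\}\times\{1,\dots,2M\}$:

* $L_1=\partial$ and $f_1(y)=y\chi(y)$;
* $L_2=\partial^2$ and $f_2(y)=y^2\chi(y)/2$;
* $L_{(\pm,l)}=L_\pi$ with $\pi(dz)=\tilde k_l(|z|)1_{\pm z>0}\,dz$, and $f_{(\pm,l)}(y)=(\tilde\psi_l\chi_n)(\pm y)$, where $l$ denotes the $l$-th component.

For $\vartheta\in\mathbb R^{\mathcal C\cup\mathcal J}$, put $L_\vartheta=\sum_a\vartheta_aL_a$ and
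$$\Phi(\vartheta)=\sum_{l=0}^p\frac1{l!}\,G_1L_\vartheta^lf(0),\qquad \bar f=f-\Phi(0).$$
Let $Q(x)=\sum_{l=1}^pQ_l[x,\dots,x]$ be the degree-$p$ Taylor polynomial at $0$ of the local inverse of $\Phi-\Phi(0)$, with $Q_l$ symmetric and multilinear. For $n_0\le i\le n-p$, set
$$\Theta_i=\sum_{l=1}^pQ_l\big[\bar f(\Delta_{i+1}X/\tau_i),\dots,\bar f(\Delta_{i+l}X/\tau_i)\big].$$
Denote its $\mathcal J$-coordinates by $\Theta_i^\pm=(U_i^\pm,\dot U_i^\pm)\in\mathbb R^M\times\mathbb R^M$.

**Step 4: one linear update.** Given $M\times M$ weights $W_i^\pm$, form
$$\tilde{\boldsymbol\alpha}+\Big(\sum_{i,\pm}W_i^\pm\operatorname{diag}(U_i^\pm)\Big)^{-1}\sum_{i,\pm}W_i^\pm\dot U_i^\pm,\tag{2}$$
summing over $3n_0\le i\le n-p$. The estimator $\hat{\boldsymbol\alpha}^0$ uses $W_i^\pm=I$. The estimator $\hat{\boldsymbol\alpha}$ uses
$$W_i^\pm=\frac{\operatorname{diag}(\hat w_i^\pm)\,\tilde S}{\hat w^\pm_{i,1}},\qquad\hat w^\pm_{i,m}=\frac{(T\sqrt h)^{\tilde\alpha_m}}{n_0h}\sum_{j=i-p-n_0+1}^{i-p}U^\pm_{j,m}.$$
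These weights are $\mathcal F_{t_i}$-measurable. Finally, $\hat R_m^\pm=\sum_{ns\le i\le n-p}\tau_i^{\hat\alpha_m}U^\pm_{i,m}$.

## 3. Preliminaries

Until the end of Section 5, $p$ is fixed and satisfies (1). The letters $C$ and $\kappa>0$ denote nonrandom constants that may change from line to line, and $n$ is large. We write $E_i$ and $P_i$ for conditioning on $\mathcal F_{t_i}$.

Let $\|f\|_j=\sum_{l\le j}\|f^{(l)}\|_{L^1}$. This norm dominates $\|f^{(l)}\|_\infty$ for $l<j$. The operators $\partial$, $L_\pi$ and $G_s$ commute, and $G_s$ is a contraction for each $\|\cdot\|_j$.

**Lemma 1.** (a) $\|L_\pi f\|_j\le2\|f\|_{j+2}\int(z^2\wedge1)\,|\pi|(dz)$.

(b) If $a<2$ and $|\pi(\{y:\pm y>z\})|\le B\max(1,z^{-a})$ for all $z>0$, then $\|L_\pi f\|_\infty\le C_aB\|f\|_3$.

*Proof.* Part (a) follows from Taylor's formula and Minkowski's inequality. For (b), Fubini's theorem shows that the positive half-line contributes
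$$\int_0^1\big(f'(y+x)-f'(y)\big)\,\pi((x,1])\,dx+\int_0^\infty f'(y+x)\,\pi((x\vee1,\infty))\,dx .$$
This is bounded by $C_aB\|f''\|_\infty+B\|f'\|_{L^1}$. The negative half-line is treated in the same way. ∎

**Rescaled increments.** For an $\mathcal F_t$-measurable $u\in[\sqrt h,1]$, let $Y_s=(X_{t+sh}-X_t)/u$ for $0\le s\le1$, and let $\varepsilon_u=hu^{-\alpha}$. The generator of $Y$ is
$$\mathcal A_s=\frac{hc_{t+sh}}{2u^2}\,\partial^2+\beta_s\partial+L_{\Pi_s},\qquad\beta_s=\frac hu\Big(b_{t+sh}-\int_{u<|x|\le1}x\,\nu_{t+sh}(dx)\Big),$$
where $\Pi_s$ is the image of $h\nu_{t+sh}$ under $x\mapsto x/u$. By (A1),
$$\int(z^2\wedge1)\,\Pi_s(dz)\le C\varepsilon_u,\qquad|\beta_s|\le C\Big(\frac hu+\varepsilon_u\Big)\log n,\qquad\beta_s^2\le n^{-\kappa}\varepsilon_u.\tag{3}$$
Let $Y^c$ be the continuous martingale part of $Y$. Separating the drift, the compensated small jumps and the jumps larger than $1$ gives
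$$E[(Y_s-Y_s^c)^2\wedge1\mid\mathcal F_t]\le C\varepsilon_u.\tag{4}$$
For $t'\le t$, let $\Pi^{[t']}$ be the measure with tails $h\sum_mr^\pm_{m,t'}(uz)^{-\alpha_m}$. Then $\Pi_s-\Pi^{[t']}$ satisfies the hypothesis of Lemma 1(b) with $a=\alpha$ and
$$B=C\Big(hu^{-\rho}+\varepsilon_u\max_{m,\pm}|r^\pm_{m,t+sh}-r^\pm_{m,t'}|\Big).\tag{5}$$
Indeed, this is (A1) for $z\le1/u$, and both tails are $O(h)$ for $z>1/u$.

We also use the exponential inequality for continuous martingales started at $0$:
$$P(|N_s|>x,\ \langle N\rangle_s\le v)\le2e^{-x^2/2v}.\tag{6}$$

**Lemma 2.** (a) The event $\Omega_n=\{|\tilde\alpha_m-\alpha_m|\le n^{-0.3\gamma_m}\text{ for all }m\}\in\mathcal F_{t_{n_0}}$ has probability tending to $1$.

(b) $P(|\hat c_i-c_{t_i}|>n^{-1/p})\le Cn^{-1+5/p}$ for $i\ge n_0$.

*Proof.* (a) Take $t=t_i$, $u=n^{-1/3}$ and $f=F(2^j\cdot)$. Then $h/u^2$, $|\beta_s|$ and $\varepsilon_u$ are all $O(u)$. By (4) and (6), $P_i(Y_s\in\operatorname{supp}f)\le C\varepsilon_u$. Itô's formula and (5) therefore give
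$$E_if(Y_1)=\int_0^1E_i\,L_{\Pi^{[t]}}f(Y_s)\,ds+O(u\varepsilon_u+hu^{-\rho}+\varepsilon_uh^H).$$
The function $L_{\Pi^{[t]}}f$ and its first two derivatives are $O(\varepsilon_u)$. By Itô's formula again, the integrand equals $L_{\Pi^{[t]}}f(0)+O(u\varepsilon_u)$. All these errors are $O(hu^{-\alpha/2})$, and $E_if(Y_1)^2\le C\varepsilon_u$. Summing over $i$ yields
$$N_j=\sum_ma_m2^{j\alpha_m}+O_P(u^{-\alpha/2}),\qquad a_m=u^{-\alpha_m}\,h\sum_{i<n_0}(r^+_{m,t_i}+r^-_{m,t_i})\int_0^\infty Fk_{\alpha_m}.$$
By (A3) and right-continuity, $a_mu^{\alpha_m}\log n$ has a positive limit.

We now argue as in Prony's method. Put $z_m=2^{\alpha_m}$ and $\tilde z_m=2^{\tilde\alpha_m}$. By the definition of the pilot,
$$\sum_m(a_mz_m^j-\tilde a_m\tilde z_m^j)=O_P(u^{-\alpha/2}),\qquad 0\le j<2M.$$
Combine these relations using the bounded coefficients of the polynomial $\prod_l(z-\tilde z_l)\prod_{l\ne m}(z-z_l)$, which has degree $2M-1$. This gives $\prod_l|z_m-\tilde z_l|=O_P(u^{\gamma_m}\log n)$.

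So each of the $M$ distinct points $z_m$ is approached by some $\tilde z_l$, and the ordering forces $l=m$. The other factors stay away from zero. Hence $\tilde\alpha_m-\alpha_m=O_P(n^{-\gamma_m/3}\log n)$.

(b) Take $u=\sqrt h$ and $t=t_{j-1}$. By (A2), $Y_1^c$ is within $Ch^H$, in conditional $L^2$, of a conditionally $N(0,c_t)$ variable. The function $q(y)=y^2\wedge\log^2n$ satisfies $|q(y+x)-q(y)|\le2(|x|\wedge1)\log^2n$. With (4), this gives
$$|E_{j-1}q(Y_1)-c_{t_{j-1}}|\le C(h^H+h^{(2-\alpha)/4})\log^2n=o(n^{-1/p}).$$
By Azuma's inequality, the average of the $\ell_n$ centred terms exceeds $n^{-1/p}/4$ in absolute value with probability at most $2\exp(-\kappa n^{1/p}/\log^4n)$.

It remains to bound the average of $c_{t_{j-1}}-c_{t_i}$. Its Hölder part is $O((\ell_nh)^H)=o(n^{-1/p})$. Its other part has second moment at most $K\ell_nh$. Chebyshev's inequality finishes the proof. ∎

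## 4. The local statistics are almost unbiased

Put $\varepsilon=h\tau^{-\alpha}$, so that $\sqrt{\varepsilon h}=h\tau^{-\alpha/2}$. Write $x\lesssim y$ for $x\le C\eta^{-C}y$. On $\Omega_n$ we have $T\asymp\sqrt{\log n}$, so a quantity that is $\lesssim1/T$ tends to zero.

Since $(1+5\eta)(1-\eta)^2/(1+\eta)\ge1+\eta$, and $n^{-\kappa\eta}$ decays faster than any power of $\log n$, we have on $\Omega_n$
$$2\exp\Big(-\frac{T^2(1-\eta)^2}{2(1+\eta)}\Big)\le\varepsilon.\tag{7}$$

Call a monomial *pure* if it involves only $\mathcal C$-variables. Constants count as pure.

**Lemma 3.** The following hold uniformly on $\Omega_n$.

1. The matrix $A=\Phi'(0)$ is invertible, and $\Lambda_n:=(A^{-1})_{\mathcal J\mathcal J}\to\operatorname{diag}(\Gamma^{-1},\Gamma^{-1})$.
2. All coefficients of $\Phi$ and $Q$ are $\lesssim1$ in absolute value, and $|\Phi(0)|\lesssim T^{-2}$.
3. The coefficients of pure monomials in $\Phi_{\mathcal J}$ and $Q_{\mathcal J}$ are $\lesssim\varepsilon$ in absolute value.
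4. $|Q(\Phi(\vartheta)-\Phi(0))-\vartheta|\lesssim|\vartheta|^{p+1}$ for $|\vartheta|\le1$.

*Proof.* We have $\|f_a\|_j\lesssim1$ for each fixed $j$. Lemma 1(a) then bounds the coefficients of $\Phi$. For any smooth $g$, $|G_1g(0)-g(0)|\le\|g''\|_\infty/T^2$. Hence $|\Phi(0)|\lesssim T^{-2}$ and $|A_{ab}-L_bf_a(0)|\lesssim T^{-2}$.

The matrix $(L_bf_a(0))_{a,b}$ is block triangular. Its $\mathcal C\mathcal C$ block is $I$ and its $\mathcal J\mathcal C$ block is zero. Its $\mathcal J\mathcal J$ block tends to $\operatorname{diag}(\Gamma,\Gamma)$ by dominated convergence. This proves 1 and shows $|A^{-1}|\lesssim1$.

The coefficients of $Q$ are universal polynomials in the entries of $A^{-1}$ and the coefficients of $\Phi$. This gives 2. The expression in 4 is a polynomial with coefficients $\lesssim1$ and no terms of degree at most $p$, which proves 4.

A pure coefficient of $\Phi_a$, $a\in\mathcal J$, is a multiple of some $G_1f_a^{(j)}(0)$. Since $f_a$ vanishes on $[-1,1]$, this is $\lesssim P(|Z|>T)\le\varepsilon$. Setting these coefficients to zero changes $A^{-1}$, and hence the coefficients of $Q$, by $\lesssim\varepsilon$. The modified map $\Phi-\Phi(0)$ preserves the subspace $\{\vartheta_{\mathcal J}=0\}$. So does its local inverse, whose $\mathcal J$-components therefore contain no pure monomials. This proves 3. ∎

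Let
$$\Omega_{n,i}=\Omega_n\cap\{|\hat c_i-c_{t_i}|\le n^{-1/p}\}\in\mathcal F_{t_i}.$$
On this event, $\tau_i/(\tau\sqrt{c_{t_i}})\to1$ uniformly.

Put $\delta=\boldsymbol\alpha-\tilde{\boldsymbol\alpha}$ and $\lambda^\pm_{i,m}=hr^\pm_{m,t_i}\tau_i^{-\alpha_m}$. Define the local parameter $\vartheta_i$ by
$$\vartheta_{i,1}=-\frac h{\tau_i}\sum_m(r^+_{m,t_i}-r^-_{m,t_i})\int_{\tau_i}^1xk_{\alpha_m}(x)\,dx,\qquad\vartheta_{i,2}=\frac{c_{t_i}/\hat c_i-1}{2T^2},$$
$$\vartheta_i^\pm=\big(\lambda_i^\pm,\ \operatorname{diag}(\delta)\lambda_i^\pm\big).$$
On $\Omega_{n,i}$ we have $|\vartheta_i|\le Cn^{-1/p}$ and $|\vartheta_{i,\mathcal J}|\le C\varepsilon$.

**Proposition 4.** On $\Omega_{n,i}$,
$$|E_i\Theta_{i,\mathcal J}-\vartheta_{i,\mathcal J}|\lesssim\frac{\sqrt{\varepsilon h}}T,\qquad E_i\Big|\Theta_{i,\mathcal J}-\Lambda_n\sum_{t_i<t\le t_{i+1}}f_{\mathcal J}\Big(\frac{\Delta X_t}{\tau_i}\Big)\Big|^2\lesssim\frac\varepsilon{T^2}.$$

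*Proof.* Write $\vartheta=\vartheta_i$. For $1\le j\le p$, let $Y^j$ be the rescaled increment with $t=t_{i+j-1}$ and $u=\tau_i$. We use two terms for random variables:

* $\xi$ is *small* if $|\xi|\lesssim h^H+\xi'$ with $E_i\xi'^2\lesssim h/T^2$;
* $\zeta$ is *rare* if $|\zeta|\lesssim1$ and $E_i|\zeta|\lesssim\varepsilon$.

By the Cauchy–Schwarz inequality and $H>\alpha/4$,
$$E_i|\xi\zeta|\lesssim\varepsilon h^H+\sqrt{\varepsilon h}/T\lesssim\sqrt{\varepsilon h}/T\qquad\text{for small }\xi\text{ and rare }\zeta.\tag{8}$$

*Step 1: the generator.* The generator of $Y^j$ can be written as
$$\mathcal A_s=\frac1{2T^2}\partial^2+L_\vartheta+\xi_1\partial+\xi_2\partial^2+L_\pi .$$
Here $\xi_2=(c_{t+sh}-c_{t_i})/(2T^2\hat c_i)$, which is small by (A2).

Next, $\xi_1=\beta_s-\vartheta_1$. Put $\Delta r=\max_{m,\pm}|r^\pm_{m,t+sh}-r^\pm_{m,t_i}|$. Integrating by parts in (A1) and using $\rho<1$, we get
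$$|\xi_1|\le Ch/\tau+C(h/\tau+\varepsilon)\,\Delta r\,\log n.$$
Since $h/\tau\asymp\sqrt h/T$, the variable $\xi_1$ is small.

Finally, $\pi$ is $\Pi_s$ minus the measure with tails $\sum_m\lambda^\pm_{i,m}z^{-\tilde\alpha_m}(1-\delta_m\log z)$. By (5) and Taylor's formula in the exponent, Lemma 1(b) applies to $\pi$ with $a=1+\alpha/2$ and
$$B=C\Big(h\tau^{-\rho}+\varepsilon\,\Delta r+\sum_mh\tau^{-\alpha_m}\delta_m^2\Big).$$
We have $\rho<\alpha/2$, $\;H>\alpha/4$ and $\tau^{-\gamma_m}\delta_m^2\le n^{-0.1\gamma_m}$. Hence $(E_iB^2)^{1/2}\le n^{-\kappa}\sqrt{\varepsilon h}$.

*Step 2: exceedances are rare.* Let $\mathcal V_j=\{\int_0^1|c_{t+sh}/\hat c_i-1|\,ds>\eta\}$. By (A2) and Chebyshev's inequality, $P_i(\mathcal V_j)\lesssim h$.

The variable $Y_s^{j,c}+\sqrt{1-s}\,Z/T$ is the terminal value of a continuous martingale, obtained by appending an independent Brownian motion. Outside $\mathcal V_j$, its bracket is at most $(1+\eta)/T^2$. Apply (4) at level $\eta$, and apply (6) and (7) at level $1-\eta$. This gives
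$$P_{i+j-1}\big(|Y_s^j+\sqrt{1-s}\,Z/T|>1\big)\lesssim\varepsilon+P_{i+j-1}(\mathcal V_j).\tag{9}$$
The same bound holds without the $Z$ term. In particular, $\bar f_a^j:=\bar f_a(Y_1^j)$ is rare for $a\in\mathcal J$.

*Step 3: one increment.* Define
$$v_a(s,y)=\sum_{l=0}^p\frac{(1-s)^l}{l!}\,G_{1-s}L_\vartheta^lf_a(y).$$
Then $v_a(1,\cdot)=f_a$, $\;v_a(0,0)=\Phi_a(\vartheta)$ and $\|v_a(s,\cdot)\|_3\lesssim1$. Moreover,
$$\Big|\Big(\partial_s+\frac{\partial^2}{2T^2}+L_\vartheta\Big)v_a\Big|=\frac{(1-s)^p}{p!}\,\big|G_{1-s}L_\vartheta^{p+1}f_a\big|\lesssim|\vartheta|^{p+1}\lesssim h .$$
By Itô's formula, the error $d_a^j=E_{i+j-1}f_a(Y_1^j)-\Phi_a(\vartheta)$ satisfies
$$|d_a^j|\lesssim h+\int_0^1E_{i+j-1}\Big[B+|\xi_1\,\partial v_a(s,Y_s^j)|+|\xi_2\,\partial^2v_a(s,Y_s^j)|\Big]ds .$$
By Jensen's inequality, every $d_a^j$ is small.

Now let $a\in\mathcal J$, and expand the powers $L_\vartheta^l$ in $\partial v_a$ and $\partial^2v_a$. Terms that contain a jump operator are $\lesssim\varepsilon$. The other terms are $\lesssim P(|y+\sqrt{1-s}\,Z/T|>1)$, because $f_a$ vanishes on $[-1,1]$. By (9), $\partial v_a(s,Y^j_s)$ and $\partial^2v_a(s,Y_s^j)$ are rare. So (8) gives
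$$E_i|d_a^j|\lesssim\sqrt{\varepsilon h}/T,\qquad a\in\mathcal J.\tag{10}$$

*Step 4: products.* Let $\bar\Phi=\Phi(\vartheta)-\Phi(0)$. By Lemma 3, $|\bar\Phi|\lesssim1$ and $|\bar\Phi_{\mathcal J}|\lesssim\varepsilon$. Successive conditioning gives
$$E_i\prod_{j\le l}\bar f^j_{a_j}-\prod_{j\le l}\bar\Phi_{a_j}=\sum_{j\le l}E_i\Big[d^j_{a_j}\prod_{j'<j}\bar f^{j'}_{a_{j'}}\Big]\prod_{j<j'\le l}\bar\Phi_{a_{j'}}.$$
Multiply this by the corresponding coefficient of $Q_{\mathcal J}$, and consider the $j$-th term.

If $a_j\in\mathcal J$, use (10). If another index $a_{j'}$ lies in $\mathcal J$, then its factor is rare. If no index lies in $\mathcal J$, then the coefficient is rare by Lemma 3. In the last two cases (8) applies, since $d^j_{a_j}$ is small.

Thus $|E_i\Theta_{i,\mathcal J}-Q_{\mathcal J}(\bar\Phi)|\lesssim\sqrt{\varepsilon h}/T$. Since $|Q(\bar\Phi)-\vartheta|\lesssim h$, the first claim follows.

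*Step 5: second moments.* We have $|f_a(y)|\lesssim|y|\wedge1$ and $E_{i+j-1}[(Y_s^j)^2\wedge1]\le C/T^2$. Hence $E_{i+j-1}|\bar f^j_a|^2\lesssim T^{-2}$ for every $a$.

Consider a product of $l\ge2$ factors with an index in $\mathcal J$, and condition on $\mathcal F_{t_{i+l-1}}$. If that index is not the last one, the second moment is $\lesssim\varepsilon/T^2$. If it is the last one, (9) gives the bound $\lesssim\varepsilon/T^2+h\lesssim\varepsilon/T^2$. Pure terms and $\Phi_{\mathcal J}(0)$ are $\lesssim\varepsilon$. Therefore
$$E_i|\Theta_{i,\mathcal J}-\Lambda_nf_{\mathcal J}(Y_1^1)|^2\lesssim\varepsilon/T^2.$$

Finally, let $Y=Y^1$ and $f=f_a$ with $a\in\mathcal J$. The function $f^\sharp(y,z)=f(y+z)-f(y)-f(z)$ satisfies $|f^\sharp(y,z)|\lesssim(|y|\wedge1)(|z|\wedge1)$. By Itô's formula,
$$f(Y_1)-\sum_{s\le1}f(\Delta Y_s)=\int_0^1f'(Y)\,dY^c+\int_0^1\!\!\int f^\sharp(Y_{s-},z)\,\tilde\mu^Y(ds,dz)+\int_0^1\Big(\mathcal A_sf(Y_s)-\int f\,d\Pi_s\Big)ds .$$
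By (3) and (9), the first two terms have second moments $\lesssim\varepsilon/T^2$. The third has second moment $\lesssim\varepsilon/T^4+n^{-\kappa}\varepsilon+\varepsilon^2$. Hence
$$E_i\Big|f_{\mathcal J}(Y_1)-\sum_{s\le1}f_{\mathcal J}(\Delta Y_s)\Big|^2\lesssim\varepsilon/T^2,\tag{11}$$
which completes the proof. ∎

## 5. Proof of Theorem 1

Call the index $i$ *good* if $\Omega_{n,i}$ occurs. On $\Omega_n$ we have $|\Theta_i^\pm|+|\vartheta_i^\pm|\lesssim1$ for all $i$. By Lemma 2, the number of indices that are not good is $O_P(n^{5/p})$, and $5/p<\alpha/4$. Therefore
$$\tau^{\alpha/2}\sum_{i\text{ not good}}\big(1+|\Theta_i^\pm|+|\vartheta_i^\pm|\big)=O_P(n^{-\kappa}).\tag{12}$$

**Proposition 5.** Let $W_i$ be $\mathcal F_{t_i}$-measurable matrices with $2M$ columns and $|W_i|\le C_0$. Assume $W_i=0$ unless $n_0\le i\le n-p$.

(a) $\displaystyle E\max_l\Big|\tau^{\alpha/2}\sum_{i\le l,\ i\text{ good}}W_i(\Theta_i^\pm-\vartheta_i^\pm)\Big|\le CC_0$.

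(b) Suppose $\int_0^1|W_{\lceil nt\rceil-1}-W(t)|^2dt\to0$ in probability, with $W$ bounded and predictable. Then
$$\tau^{\alpha/2}\sum_iW_i(\Theta_i^\pm-\vartheta_i^\pm)=\mathcal Z_n^\pm(W\Gamma^{-1})+o_P(1).$$

(c) For bounded predictable $W^\pm$, stably in law,
$$\sum_\pm\mathcal Z_n^\pm(W^\pm)\to MN\Big(0,\ \sum_\pm\int_0^1w_1^\pm\,W^\pm\Gamma W^{\pm\top}dt\Big).$$

*Proof.* Put
$$\zeta_i=\Lambda_n\int_{t_i}^{t_{i+1}}\!\!\int f_{\mathcal J}(x/\tau_i)\,\tilde\mu(dt,dx),\qquad \omega_i=1_{\Omega_{n,i}}(\Theta_{i,\mathcal J}-\vartheta_{i,\mathcal J}-\zeta_i).$$
The compensator in $\zeta_i$ is $\lesssim\varepsilon$. So Proposition 4 gives $|E_i\omega_i|\lesssim\sqrt{\varepsilon h}/T$ and $E|\omega_i|^2\lesssim\varepsilon/T^2$.

The variable $\omega_i$ is $\mathcal F_{t_{i+p}}$-measurable. Split the indices into residue classes modulo $p$, and apply Doob's inequality to the centred terms in each class. This gives
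$$\tau^{\alpha/2}E\max_l\Big|\sum_{i\le l}W_i\omega_i^\pm\Big|\lesssim C_0\,\tau^{\alpha/2}\,\frac{n\sqrt{\varepsilon h}+\sqrt{n\varepsilon}}T=\frac{2C_0}T.\tag{13}$$

It remains to treat the stochastic integrals. Choose $\alpha'<\alpha$ larger than $\rho$, than $2(\alpha-\alpha_M)$, and than $\alpha_2$ if $M\ge2$. The tails of $\nu_t$ then equal $r_{1,t}^\pm x^{-\alpha}+O(x^{-\alpha'})$.

Let $\Psi$ vanish outside $[\tau/C,1]$. Suppose its supremum and total variation on each interval $[x,2x]$ are at most $(\log n)^C(x/\tau)^{\alpha'}$. Integrating by parts on $O(\log n)$ dyadic intervals gives, for almost every $t$,
$$\tau^\alpha\int_{\pm x>0}\Psi(|x|)\,\nu_t(dx)=w_1^\pm(t)\int_0^\infty\Psi(\tau\sqrt{c_t}\,z)\,k_\alpha(z)\,dz+O(n^{-\kappa}).\tag{14}$$
For good $i$, this applies to all quadratic expressions in the two functions
$$x\mapsto(\tilde\psi\chi_n)(x/\tau_i)\qquad\text{and}\qquad x\mapsto\psi\big(x/(\tau\sqrt{c_t})\big)1_{x\le1}.$$
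For these expressions, the integrand on the right of (14) is dominated by the integrable function $Cz^{\alpha'}k_\alpha(z)1_{z>1/C}$.

In particular $E[1_{\Omega_{n,i}}|\zeta_i|^2]\le C\varepsilon$. Together with (13) and Doob's inequality, this proves (a).

For good $i=\lceil nt\rceil-1$ and almost every $t$, we have $\tau_i/(\tau\sqrt{c_t})\to1$. Also $\tilde\psi\chi_n\to\psi$ locally uniformly away from $z=1$. So (14), applied to the squared difference of the two functions, tends to zero boundedly. Now use the Itô isometry, $\Lambda_n\to\operatorname{diag}(\Gamma^{-1},\Gamma^{-1})$ and $\max_iP(\Omega_{n,i}^c)\to0$. They give
$$\tau^{\alpha/2}\sum_{i\text{ good}}W_i\zeta_i^\pm-\mathcal Z_n^\pm(W\Gamma^{-1})\to0\quad\text{in }L^2.\tag{15}$$
With (12) and (13), this proves (b).

For (c), by the Cramér–Wold device it suffices to treat a scalar martingale $\mathcal M^n_t=\int_0^t\!\int\varphi_n\,d\tilde\mu$ of the stated form. We have $\sup|\varphi_n|\le C\tau^{\gamma_M}\log n\to0$. By (14), $\iint\varphi_n^2\,\nu_t(dx)dt$ is bounded and converges to the stated variance $\Sigma$.

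Put $A^n_t=\int_0^t\!\int(e^{\mathrm i\varphi_n}-1-\mathrm i\varphi_n)\,\nu_s(dx)ds$. This process is bounded, and $A_1^n\to-\Sigma/2$. The process $\mathcal E^n=\exp(\mathrm i\mathcal M^n-A^n)$ is a bounded, purely discontinuous martingale with $|\Delta\mathcal E_t^n|\le C|\varphi_n(t,\Delta X_t)|$.

Let $\zeta$ be bounded and $\mathcal F_1$-measurable, and put $N_t=E[\zeta e^{-\Sigma/2}\mid\mathcal F_t]$. For every $a>0$, the Cauchy–Schwarz inequality gives
$$\big|E[(\mathcal E_1^n-1)N_1]\big|=\Big|E\sum_t\Delta\mathcal E^n_t\,\Delta N_t\Big|\le C\Big(E\sum_t(\Delta N_t)^21_{0<|\Delta X_t|\le a}\Big)^{1/2}+C_a\sup|\varphi_n| .$$
Let $n\to\infty$ and then $a\to0$. We obtain $E[\zeta e^{\mathrm i\mathcal M_1^n}]\to E[\zeta e^{-\Sigma/2}]$, which is stable convergence. ∎

**Proof of Theorem 1(a) and (b).** For good $i$ we have, uniformly,
$$\tau^{\alpha_m}\lambda^\pm_{i,m}=h\big(r^\pm_{m,t_i}c_{t_i}^{-\alpha_m/2}+o(1)\big).$$
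By Proposition 5(a) and (12), the partial sums of $\tau^{\alpha_m}(U^\pm_{i,m}-\lambda^\pm_{i,m})$ are uniformly $O_P(\tau^{\gamma_m})$. The same holds with bounded adapted weights. Also $(T\sqrt h)^{\tilde\alpha_m}/\tau^{\alpha_m}\to1$ on $\Omega_n$.

Hence, uniformly in $i$, the estimate $\hat w^\pm_{i,m}$ differs by $o_P(1)$ from the average of $r^\pm_{m,t_j}c_{t_j}^{-\alpha_m/2}$ over its window. For $i=\lceil nt\rceil-1$, this average converges boundedly to $w^\pm_m(t)$.

In case (b), the averages with $m=1$ are bounded below. So all the weights are bounded by a constant $C_0$ with probability tending to one, and we may replace $W_i^\pm$ by $W_i^\pm1_{|W_i^\pm|\le C_0}$. In the sense of Proposition 5(b), the weights then converge to
$$W^\pm=I\ \text{ in case (a)},\qquad W^\pm=\operatorname{diag}(w^\pm)S/w_1^\pm\ \text{ in case (b)}.$$
The same estimates give, in probability,
$$\sum_{i,\pm}W_i^\pm\operatorname{diag}(U_i^\pm)\operatorname{diag}(\tau^{\alpha_m})\to\mathcal K:=\sum_\pm\int_0^1W^\pm\operatorname{diag}(w^\pm)\,dt.\tag{16}$$
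The limit is $\operatorname{diag}(\bar w)$ in case (a) and $\mathcal I$ in case (b). Both are invertible.

By (2), the estimation error is
$$\Big(\sum_{i,\pm}W_i^\pm\operatorname{diag}(U_i^\pm)\Big)^{-1}\sum_{i,\pm}W_i^\pm\big(\dot U_i^\pm-\operatorname{diag}(\delta)U_i^\pm\big).$$
By the definition of $\vartheta_i^\pm$,
$$\dot U_i^\pm-\operatorname{diag}(\delta)U_i^\pm=\big(-\operatorname{diag}(\delta),\,I\big)(\Theta_i^\pm-\vartheta_i^\pm).$$
Since $\delta\to0$, Proposition 5(b) and (16) yield, for either estimator,
$$D_n(\hat{\boldsymbol\alpha}-\boldsymbol\alpha)=\mathcal K^{-1}\Xi_n+o_P(1),\qquad\Xi_n=\sum_\pm\mathcal Z_n^\pm\big(W^\pm(0,I)\Gamma^{-1}\big).\tag{17}$$
We have $(\Gamma^{-1})_{22}=S^{-1}$. So by Proposition 5(c), $\Xi_n$ is asymptotically mixed normal with covariance $\sum_\pm\int w_1^\pm W^\pm S^{-1}W^{\pm\top}dt$. This equals $\bar w_1S^{-1}$ in case (a) and $\mathcal I$ in case (b), which proves both statements.

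**Proof of Theorem 1(c).** By (12) and $\tau_i\le C\tau\log n$, indices that are not good contribute $o_P(\tau^{\gamma_m})$. Put
$$J(a)=\tau^{\alpha/2}\sum_{i\ge ns,\ i\text{ good}}(\tau_i/\tau)^a\,(U^\pm_{i,m}-\lambda^\pm_{i,m}).$$
By Proposition 5(a), $\sup_{a\in[0,2]}|J(a)|\le|J(0)|+\int_0^2|J'(a)|\,da=O_P(1)$. Since $\tau^{\hat\alpha_m-\alpha_m}\to1$,
$$\hat R^\pm_m=h\sum_{i\ge ns,\ i\text{ good}}r^\pm_{m,t_i}\,\tau_i^{\hat\alpha_m-\alpha_m}+O_P(\tau^{\gamma_m}).$$
For good $i$ we have, uniformly, $\tau_i^{\hat\alpha_m-\alpha_m}=1+(\hat\alpha_m-\alpha_m)\log\tau+O_P(\tau^{\gamma_m})$. The error of the Riemann sum is $O_P(h^H+hn^{5/p})=o_P(\tau^{\gamma_m})$. This proves (c).

**The data-driven order.** With probability tending to one, $\hat p$ lies in a fixed finite set of integers satisfying (1). The leading terms in (17) and in (c) do not depend on $p$. So all conclusions hold for $\hat p$ as well. ∎

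## 6. Proof of Theorem 2

Here $X$ has independent increments. We write $\mathrm{pl}$ for a factor bounded by a power of $\log n$, and $\phi$ for the standard normal density. For any probability law $\mathsf P$ and any function $f_2>0$, the Cauchy–Schwarz inequality gives
$$\int\frac{(f_1*\mathsf P)^2}{f_2*\mathsf P}\le\int\frac{f_1^2}{f_2}.\tag{18}$$

Write the perturbed Lévy measure as $(1+q_n)\nu_t$, and use the variable $z=|x|/(\tau\sqrt{c_t})$ on each half-line. In this variable, $\nu_t$ has density $\sum_m\tau^{-\alpha_m}w_m^\pm k_{\alpha_m}(z)$. On $|x|\le1$ this is of exact order $\tau^{-\alpha}z^{-1-\alpha}$. The measure $q_n\nu_t$ has density
$$\tau^{-\alpha/2}\sum_m\Big(e_m^\pm k_{\alpha^n_m}(z)+w_m^\pm\tau^{-\gamma_m}\big(k_{\alpha_m^n}(z)-k_{\alpha_m}(z)\big)\Big).$$
The sum converges pointwise to $g^{\pm\top}k(z)$. Its absolute value is at most
$$C(1+|\log z|)\sum_mz^{-1-\alpha_m}\max(z,1/z)^{|\alpha_m^n-\alpha_m|}.\tag{19}$$
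The last factor is bounded on $\sqrt h<|x|\le1$.

**Step 1: only jumps with $\sqrt h<|x|\le1$ matter.** Put $q=q_n1_{\sqrt h<|x|\le1}$. Let $\bar P^n$ be the law of the observations after the change of measure given by the stochastic exponential of $\iint q\,d\tilde\mu$. We claim that $\|\bar P^n-P^n_{a,e}\|_{TV}\to0$. The two models differ in three ways.

First, their Lévy measures differ on $|x|>1$. By (19), the difference has total mass $O(\tau^{\gamma_M}\log n)\to0$.

Second, their drifts differ by $\int xq\,d\nu_t$. This is at most $\mathrm{pl}\cdot(\tau^{1-\alpha/2}+\tau^{\gamma_M})\to0$ in absolute value, and is negligible because $c\ge1/K$.

Third, their compensated jumps of size at most $\sqrt h$ differ. Fix $i$ and put $\sigma_i^2=\int_{t_{i-1}}^{t_i}c_t\,dt$. Let $\pi$ be the resulting difference between the Lévy measures of $\Delta_iX/\sigma_i$. It is supported in $[-\sqrt K,\sqrt K]$, and (19) gives $\int y^2|\pi|(dy)\le\mathrm{pl}\cdot h\tau^{-\alpha/2}$.

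Interpolate linearly between the two Lévy measures. This gives densities $p_s=\phi*\mathsf P_s$ for $0\le s\le1$. Taking Fourier transforms shows that $\partial_sp_s=\dot\phi*\mathsf P_s$, where
$$\dot\phi(x)=\phi(x)\int(e^{xy-y^2/2}-1-xy)\,\pi(dy).$$
The integrand has squared $L^2(\phi)$-norm $e^{y^2}-1-y^2\le Cy^4$. By (18) and Minkowski's inequality,
$$\int(\sqrt{p_1}-\sqrt{p_0})^2\le\frac14\sup_s\int\frac{(\partial_sp_s)^2}{p_s}\le\mathrm{pl}\cdot h^2\tau^{-\alpha}.$$
The sum over $i$ is at most $\mathrm{pl}\cdot\varepsilon\to0$. This proves the claim.

**Step 2: linearisation.** Write $\mathcal M_i(q)=\int_{t_{i-1}}^{t_i}\!\int q\,d\tilde\mu$, and let $\mathcal E_i$ be the corresponding stochastic exponential over $(t_{i-1},t_i]$. By independence,
$$\frac{d\bar P^n}{dP^n_{0,0}}=\prod_i\mathcal L_i,\qquad\mathcal L_i=E[\mathcal E_i\mid\Delta_iX].$$
By (19), $q^2\nu_t$ has $z$-density at most $C(1+|\log z|)^2\sum_mz^{-1-2\gamma_m}$. It is supported on $z\ge1/(C\sqrt{\log n})$. Hence $v_i:=E\mathcal M_i(q)^2\le\mathrm{pl}\cdot h$, and
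$$\sum_iE(\mathcal E_i-1-\mathcal M_i(q))^2=\sum_i(e^{v_i}-1-v_i)\to0.\tag{20}$$

**Step 3: jumps above the threshold are effectively observed.** Let $q_*=\tau^{\alpha/2}g^{\pm\top}\psi(z)1_{|x|\le1}/w_1^\pm$ on $\pm x>0$. By dominated convergence,
$$\iint(q1_{z>1}-q_*)^2\,\nu_t(dx)dt\to0.$$
Now use (11) and the $L^2$ approximation that proves (15), with $\tilde{\boldsymbol\alpha}=\boldsymbol\alpha$ and $\hat c_i=c_{t_i}$. With these choices their proofs apply to every index. They show that $\mathcal M_i(q_*)$ is approximated by
$$\tau^{\alpha/2}\sum_\pm\frac{g^{\pm\top}}{w_1^\pm}(t_{i-1})\,(\psi\chi_n)(\pm\Delta_iX/\tau_{i-1}),$$
with squared $L^2$ errors that sum to $o(1)$. This expression is a function of $\Delta_iX$. Since conditional expectation is an $L^2$ projection,
$$\sum_iE\big(E[\mathcal M_i(q1_{z>1})\mid\Delta_iX]-\mathcal M_i(q_*)\big)^2\to0.\tag{21}$$

**Step 4: jumps below the threshold carry no information.** We show that
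$$\sum_iE\big(E[\mathcal M_i(q1_{z\le1})\mid\Delta_iX]\big)^2\to0.\tag{22}$$
Fix $\omega\in(0,1/2)$. The range $1-\omega<z\le1$ contributes at most $C\omega$. So it suffices to treat $q'=q1_{z\le1-\omega}$ for each fixed $\omega$.

Let $N$ be the number of jumps with $|x|>\sqrt h$ in $(t_{i-1},t_i]$. It is Poisson with mean $\lambda\asymp h^{1-\alpha/2}$. Let $\Sigma$ be the sum of $q'$ over these jumps, so that $\mathcal M_i(q')=\Sigma-E\Sigma$. By the Cauchy–Schwarz inequality,
$$(E\Sigma)^2\le\lambda v_i,\qquad E[\Sigma^21_{N\ge2}]\le E[N^21_{N\ge2}]\,v_i/\lambda\le C\lambda v_i .$$
Both bounds sum to $o(1)$. Only $\Sigma1_{N=1}$ remains.

Let $\Pi$ and $\Pi'$ be the images under $x\mapsto x/\sigma_i$ of $\int_{t_{i-1}}^{t_i}1_{|x|>\sqrt h}\,\nu_t\,dt$ and $\int_{t_{i-1}}^{t_i}q'\nu_t\,dt$. Let $\mathsf P$ be the law of the drift and small-jump part of $\Delta_iX/\sigma_i$. The density $p$ of $\Delta_iX/\sigma_i$ satisfies
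$$p\ge e^{-\lambda}(\phi+\Pi*\phi)*\mathsf P,\qquad E[\Sigma1_{N=1}\mid\Delta_iX/\sigma_i=\cdot\,]\;p=e^{-\lambda}\,\Pi'*\phi*\mathsf P .$$
Also $\|\Pi'\|_{TV}^2\le\lambda v_i$. By (18) and Minkowski's inequality,
$$E\big(E[\Sigma1_{N=1}\mid\Delta_iX]\big)^2\le\lambda v_i\sup_{y\in\operatorname{supp}\Pi'}\int\frac{\phi(x-y)^2}{\phi(x)+\Pi*\phi(x)}\,dx.\tag{23}$$
Since $r_1^\pm\ge1/K$, we have $\Pi*\phi(x)\ge\lambda(1+|x|)^{-3}/C$. The denominator in (23) is at least $\phi^\omega(\Pi*\phi)^{1-\omega}$. A Gaussian integration therefore bounds the integral by
$$C\lambda^{\omega-1}(1+|y|)^3\exp\Big(\frac{\omega y^2}{2-\omega}\Big).$$
On the support of $\Pi'$,
$$y^2\le(1+o(1))(1-\omega)^2(2-\alpha)\log n\le2(1-\omega)\log(1/\lambda).$$
So (23) is at most $\mathrm{pl}\cdot v_i\,\lambda^{\omega^2/(2-\omega)}$. This sums to $o(1)$, which proves (22).

**Step 5: proof of (a).** By (20), (21) and (22),
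$$\sum_iE\big(\mathcal L_i-1-\mathcal M_i(q_*)\big)^2\to0 .$$
The variables inside the squares are independent and centred. Moreover $\sum_iE\mathcal M_i(q_*)^2\to V$. Since $\sup|q_*|\to0$ and $E\mathcal M_i(q_*)^2\le Ch$, we also have $\sum_iE\mathcal M_i(q_*)^4\to0$. Consequently, in probability,
$$\sum_i(\mathcal L_i-1)-\sum_i\mathcal M_i(q_*)\to0,\qquad\sum_i(\mathcal L_i-1)^2\to V,\qquad\max_i|\mathcal L_i-1|\to0 .$$
Expanding $\sum_i\log\mathcal L_i$ gives the stated expansion for $\bar P^n$, and Step 1 transfers it to $P^n_{a,e}$. Asymptotic normality is Proposition 5(c).

**Proof of (b).** Choose $e^\pm=-\Gamma_{11}^{-1}\Gamma_{12}\operatorname{diag}(w^\pm)a$, which is constant in the Lévy case. Then $\Gamma g^\pm=(0,\,S\operatorname{diag}(w^\pm)a)$. By (a), the log-likelihood ratio equals
$$a^\top\Xi_n-\tfrac12a^\top\mathcal Ia+o_P(1),$$
where $\Xi_n$ is as in (17) with the weights of $\hat{\boldsymbol\alpha}$. So this $M$-dimensional submodel is LAN with information $\mathcal I$ and local parameter $a=D_n(\boldsymbol\alpha^n-\boldsymbol\alpha)$. The bound in (b) is the Hájek–Le Cam local asymptotic minimax theorem for this submodel [10, Chapter 3.11].

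**Proof of (c).** For general $(a,e)$, Proposition 5(c) shows that $\Xi_n$ and the log-likelihood ratio are jointly asymptotically normal. Their asymptotic covariance is
$$\sum_\pm\int_0^1W^\pm(0,I)\,g^\pm\,dt=\mathcal Ia.$$
By (17) and Le Cam's third lemma, $D_n(\hat{\boldsymbol\alpha}-\boldsymbol\alpha)\to N(a,\mathcal I^{-1})$ under $P^n_{a,e}$. Subtracting $a$ gives the claim. ∎
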